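\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\G{\Gamma}
\def\g{\gamma}
\def\e{\varepsilon}
\def\Vol{\operatorname{Vol}}
\def\Div{\operatorname{div}}

\begin{document}
\title{Equality in Guivarc'h's inequality for non-positively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If the stochastic entropy of a closed manifold of non-positive curvature is the product of its linear drift and its volume entropy, then the universal cover is symmetric or all its non-flat factors have Anosov geodesic flows. This proves Sullivan's conjecture in non-positive curvature outside the Anosov case. The proof rests on a curvature-free description of the equality case by the Green function.
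\end{abstract}

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold, $X$ its universal cover and $p(t,x,y)$ the heat kernel of $\partial_tu=\Delta u$ on $X$. Let $\lambda_0$ be the bottom of the spectrum of $-\Delta$ on $X$. The linear drift, the stochastic entropy and the volume entropy are
\begin{align*}
\ell&=\lim_{t\to\infty}\frac1t\int d(x,y)\,p(t,x,y)\,dy,\\
h&=\lim_{t\to\infty}-\frac1t\int p(t,x,y)\ln p(t,x,y)\,dy,\\
v&=\lim_{t\to\infty}\frac1t\ln\Vol B(x,t).
\end{align*}
By \cite{L1}, \cite{Gu} and \cite{L3},
\begin{equation}\label{ineq}
4\lambda_0\le h\le \ell v\le v^2,\qquad \ell^2\le h .
\end{equation}
For symmetric spaces of non-positive curvature these are all equalities. Conversely, Ledrappier \cite{L4} proved that in non-positive curvature $\ell^2=h$ forces $X$ to be symmetric, and hence so does $\ell=v$. Ledrappier and Shu \cite{LS} extended this to manifolds without focal points. Two converses are left open in \cite{L4}. The main one concerns Guivarc'h's inequality $h\le\ell v$. In negative curvature, the assertion that only symmetric spaces satisfy $h=\ell v$ is a form of a conjecture of Sullivan (see \cite{L2}). We prove:

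\begin{theo}\label{main}
Let $M$ have non-positive curvature and satisfy $h=\ell v$. Then either $X$ is a symmetric space, or every non-Euclidean de Rham factor of $X$ has an Anosov geodesic flow and itself satisfies $h=\ell v$.
\end{theo}

So if $X$ is irreducible and not symmetric, one geodesic with a non-zero perpendicular parallel Jacobi field is enough to make the inequality strict. This applies to every rank one manifold containing a flat plane or a flat strip. We do not settle the Anosov case, which contains Sullivan's original question. Theorem \ref{main} shows that this is the only case left in non-positive curvature. For negatively curved surfaces the conjecture is proved in \cite{Ka}, \cite{L1}.

The main step uses no curvature assumption. The numbers above make sense whenever a discrete group $\G$ of isometries acts cocompactly on $X$. Contracting elements are defined in subsection \ref{contr}. A \emph{rough normed plane} in $X$ is a map from a two-dimensional normed space to $X$ which changes distances by a bounded additive amount.

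\begin{theo}\label{green}
Let $X$ be a complete connected Riemannian manifold and $\G$ a discrete cocompact group of isometries of $X$. Assume that $\G$ is not virtually cyclic and has a contracting element. Then $h=\ell v$ if and only if the Green function $G_0$ of $X$ satisfies, for some $C$,
\begin{equation}\label{pure}
C^{-1}e^{-v\,d(x,y)}\le G_0(x,y)\le Ce^{-v\,d(x,y)}\qquad\text{whenever }d(x,y)\ge1 .
\end{equation}
In that case $X$ contains no rough normed plane.

The same holds when $X$ is a locally finite Cayley graph of $\G$ and Brownian motion is replaced by a symmetric, finitely supported, generating random walk.
\end{theo}

\begin{cor}\label{cor}
{\rm(a)} Suppose that $\pi_1(M)$ is hyperbolic relative to proper subgroups, one of which is virtually $\Z^k$ with $k\ge2$. Then $h<\ell v$ for every Riemannian metric on $M$.

{\rm(b)} Let $\G$ be a right-angled Artin group which is neither free nor a non-trivial direct product, with its standard word metric. Then $h<\ell v$ for every symmetric, finitely supported, generating random walk.
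\end{cor}

Part (b) answers, for these groups and walks, Vershik's question \cite{V} about the equality case. It covers the groups $\langle a_1,\dots,a_n\mid [a_i,a_j]=1,\ |i-j|\ge2\rangle$, $n\ge3$, studied in \cite{VNB}. The criterion \eqref{pure} goes back to \cite{L1} in negative curvature. For random walks it is known on hyperbolic groups (\cite{BHM2}, \cite{GMM}) and on relatively hyperbolic groups (\cite{DG}, which also contains the random walk analogue of (a)). Those proofs start from Ancona's inequalities, or their relative version, which hold uniformly. No such tool is available for a general rank one manifold, and here Ancona's inequality comes out as a consequence of $h=\ell v$. The recent work on Katok's conjecture \cite{OAI} and on the singularity conjecture (\cite{KT}, \cite{Be}, \cite{Bo}) concerns negative curvature and is not used.

Finally, a short argument settles the other converse left open in \cite{L4}.

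\begin{theo}\label{bottom}
For every closed manifold, $4\lambda_0=h$ implies $\ell^2=h$. In non-positive curvature, therefore, $4\lambda_0=h$ holds if and only if $X$ is symmetric.
\end{theo}

In section 2 we reduce Theorem \ref{main} to Theorem \ref{green} and a statement about Gromov hyperbolic Hadamard manifolds. Theorem \ref{green} is proved in section 3. A perturbation of the random motion gives \eqref{pure} for a special class of group elements. From this we deduce the upper bound everywhere, and the upper bound then yields the lower one. In section 4 we show that a parallel Jacobi field produces cross ratios too large to be those of a Green function. Section 5 contains the proofs of Corollary \ref{cor} and Theorem \ref{bottom}.

\section{Generalities and reduction of Theorem \ref{main}}

Let $X$ and $\G$ be as in Theorem \ref{green}. Fix a point $o$ with trivial stabilizer and its Dirichlet domain $D$. We identify $\g\in\G$ with $\g o$ and put $|\g|=d(o,\g o)$. The letters $c,C$ denote positive constants which may change from line to line.

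\subsection{Contracting elements}\label{contr}

Let $f\in\G$ be such that $j\mapsto f^jo$ is a quasi-isometric embedding. For $z\in X$, choose an integer $k(z)$ such that $f^{k(z)}o$ is a point of $\langle f\rangle o$ closest to $z$. The element $f$ is \emph{contracting} if there is $\beta$ such that, whenever $|k(z)-k(z')|\ge\beta$, every minimizing geodesic from $z$ to $z'$ passes within distance $\beta$ first of $f^{k(z)}o$ and then of $f^{k(z')}o$ (see \cite{BF}, \cite{Y}). Between these two passages the geodesic stays at bounded distance from $\langle f\rangle o$. The function $k$ is coarsely Lipschitz, and
\begin{equation}\label{through}
d(z,z')\ge d(z,f^{k(z)})+d(f^{k(z)},f^{k(z')})+d(f^{k(z')},z')-4\beta\quad\text{if }|k(z)-k(z')|\ge\beta .
\end{equation}

Fix such an $f$. By \cite{BBF}, \cite{Si2} and \cite{O2}, the group $\G$ has a non-elementary acylindrical action on a geodesic Gromov hyperbolic space $Y$ in which $f$ is loxodromic. We use acylindricity in the following form: for every $r$ there is $L$ such that, if $d_Y(p,q)\ge L$, only finitely many elements move both $p$ and $q$ by at most $r$. Let $f^\pm\in\partial Y$ be the fixed points of $f$ and $E(f)$ the stabilizer of $\{f^+,f^-\}$. This group contains $\langle f\rangle$ with finite index. It contains every $w$ with $wf^+=f^-$, and every element conjugating a non-trivial power of $f$ to a power of $f$. Since $\G$ is not amenable, $\lambda_0>0$ and $v>0$.

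Fix $o_Y\in Y$. For $\g,\g'\in\G$ put $\|\g\|=d_Y(o_Y,\g o_Y)$, and let $(\g|\g')$ be the Gromov product of $\g o_Y$ and $\g'o_Y$ at $o_Y$. Choose $\delta\ge1$ such that
$$(\g|\g'')\ge\min\{(\g|\g'),(\g'|\g'')\}-\delta .$$
For $z\in X$, choose $\bar z\in\G$ with $z\in\bar zD$ and put $(z|\g)=(\bar z|\g)$. This is a coarsely Lipschitz function of $z$, uniformly in $\g$.

\subsection{The Green function}\label{prelim}

Put $G_0=\int_0^\infty p\,dt$ and $G=\min(G_0,1)$. Let $\omega_t$ be Brownian motion. Let $\theta_0=\omega_0$, and let $\theta_{j+1}$ be the point where the motion, after reaching $\theta_j$, first leaves $B(\theta_j,1)$. A \emph{chain} is a finite sequence in $X$ with consecutive distances at most $1$. For $t\ge1$ we have $p(t,x,y)\le Ce^{-\lambda_0t}$, and the parabolic Harnack inequality gives $p(t,x,y)\le CG(x,y)$. There is $r_0$ with the following properties.

\begin{enumerate}
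\item[(G1)] $G$ is symmetric, $\ln G$ is coarsely Lipschitz and bounded on the diagonal, and $G(x,z)G(z,y)\le CG(x,y)$.
\item[(G2)] For every stopping time $\tau$ of $(\theta_j)$, we have $\E_x[G(\theta_\tau,y);\tau<\infty]\le G(x,y)$. Equality holds if $\tau$ is at most the entrance time in $B(y,r_0)$.
\item[(G3)] $\P_x[\theta_j\in B(y,r_0)\text{ for some }j\ge N]\le Ce^{-cN}$.
\end{enumerate}

Indeed, $G(\cdot,y)$ is superharmonic, is harmonic outside $B(y,r_0-1)$, and tends to zero at infinity. With Harnack's inequality this gives (G1) and (G2). It also shows that the probability of visiting a ball of fixed radius about $y$ is comparable to $G(x,y)$. For (G3), the $N$-th exit occurs after time $cN$ except with probability $Ce^{-cN}$, and a visit to $B(y,r_0)$ after time $t$ has probability at most $Ce^{-\lambda_0t}$.

Put
$$\Phi(x,y)=-\ln G(x,y)-v\,d(x,y),\qquad \Phi(\g)=\Phi(o,\g o).$$
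The function $\Phi$ is symmetric, $\G$-invariant and coarsely Lipschitz. Condition \eqref{pure} says that it is bounded. We recall why $h$ is the drift of $-\ln G$ (compare \cite{BHM1}).

\begin{lem}\label{speed}
We have $\lim_t\frac1t\E_x\Phi(x,\omega_t)=h-\ell v$.
\end{lem}

\begin{proof}
Since $p\le CG$, the mean of $-\ln G(x,\omega_t)$ is at most $ht+o(t)$. On the other hand,
$$\int_{B(x,r)}G(x,y)\,dy\le1+\int_1^\infty\min(1,Ce^{Cr-\lambda_0t})\,dt\le C(1+r).$$
So $q(y)=G(x,y)(1+d(x,y))^{-3}$ is integrable. Jensen's inequality gives $-\int p\ln p\le-\int p\ln q+C$, which is the opposite bound.
\end{proof}

In particular \eqref{pure} implies $h=\ell v$. For the converse we use an auxiliary random walk.

\begin{lem}\label{walk}
If $h=\ell v$, there is a probability measure $\mu$ on $\G$, with full support and an exponential moment, whose random walk $Z_n$ satisfies
\begin{equation}\label{Z}
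\P[Z_n=\g]\le CG(o,\g),\qquad \E\,\Phi(Z_n)=o(n).
\end{equation}
\end{lem}

\begin{proof}
Let $\sigma$ be the normalized volume on $D$. There is $\kappa>0$ such that $p(1,x,y)\,dy\ge2\kappa\,\g_*\sigma$ for $x\in\g D$. So the sequence $\omega_0,\omega_1,\dots$, started with law $\sigma$, can be realized as follows. At each step, with probability $\kappa$, the new point is drawn from $\g_*\sigma$, where $\g D$ contains the present point. Otherwise it is drawn from the remaining kernel, which dominates $p(1,x,y)/2$.

Let $T_n$ be the time of the $n$-th draw of the first kind, and define $Z_n$ by $\omega_{T_n}\in Z_nD$. The increments of $Z_n$ are independent with a common law $\mu$ of full support. The variable $T_1$ is geometric and the steps have Gaussian tails, so $\mu$ has an exponential moment. If $Z_n=\g$, the motion has visited $\g D$, which gives the first assertion. By the law of large numbers, $\E\,d(\omega_{T_n},\omega_{\lfloor n/\kappa\rfloor})=o(n)$. The second assertion now follows from Lemma \ref{speed}.
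\end{proof}

Consider now a symmetric finitely supported random walk $\theta_j$ with law $\mu_0$ on a Cayley graph. Put $G=G_0/G_0(o,o)$, and let chains have jumps bounded by the largest length in the support of $\mu_0$. Then (G1) and (G2) are elementary, (G3) follows from Kesten's theorem, and Lemma \ref{speed} is proved in \cite{BHM1}. Lemma \ref{walk} holds with $\mu=\sum_{j\ge0}2^{-j-1}\mu_0^{*j}$. Subsections \ref{eff} to \ref{all} use only these facts, so they apply to both settings.

\subsection{Proof of Theorem \ref{main}}

We use Theorem \ref{green} and the following proposition, proved in section 4.

\begin{prop}\label{anosov}
Let $X$ be a Gromov hyperbolic Hadamard manifold of dimension at least two, with a discrete cocompact group of isometries. If \eqref{pure} holds, then no geodesic of $X$ has a non-zero perpendicular parallel Jacobi field.
\end{prop}

We decompose $X$ as in \cite{L4}. By the rank rigidity theorem (see \cite{B}), $X=X_0\times X_1\times\dots\times X_r$, where $X_0$ is Euclidean and each other factor is either an irreducible symmetric space or a manifold of rank one. By a theorem of Eberlein, each factor has a discrete cocompact group of isometries (see \cite{L4}, subsection 2.3). With obvious notation,
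$$h=\sum h_i\le\sum\ell_iv_i\le\Big(\sum\ell_i^2\Big)^{1/2}\Big(\sum v_i^2\Big)^{1/2}=\ell v .$$
So $h=\ell v$ implies that $h_i=\ell_iv_i$ for all $i$ and that the vectors $(\ell_i)$ and $(v_i)$ are proportional. If some $X_i$ with $i\ge1$ is symmetric, then $\ell_i=v_i>0$. Hence $\ell=v$, and $X$ is symmetric by \cite{L4}, Theorem 1.1.

Otherwise every $X_i$ with $i\ge1$ has rank one. Its group is not virtually cyclic, and it contains an axial isometry whose axis bounds no flat half plane (\cite{B}, Chapter III). Such an isometry is contracting \cite{BF}. By Theorem \ref{green}, $X_i$ satisfies \eqref{pure} and contains no flat plane. A proper cocompact CAT(0) space without flat planes is Gromov hyperbolic (\cite{BH}, III.H.1.5). By Proposition \ref{anosov}, $X_i$ has no non-zero perpendicular parallel Jacobi field. This is Eberlein's criterion \cite{E} for the geodesic flow to be Anosov. \qed

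\section{Proof of Theorem \ref{green}}

\subsection{Efficient elements}\label{eff}

Let $A,m\ge1$. Call $y\in\G$ \emph{$(A,m)$-efficient} if for every $t\ge m$ there is $z\in\G$ such that
$$|z|\le At,\qquad\text{and either }z=y\text{ or }(z|y)\ge t .$$
Taking $t>\|y\|$ shows that $|y|\le A\max(m,\|y\|)$. We shall prove that $\Phi$ is almost additive on efficient elements. The two next lemmas adapt the deviation estimates of Mathieu and Sisto \cite{MS}. The induction on scales comes from the proofs of Ancona's inequality in \cite{A} and \cite{Go}.

Given $y\in\G$, call $(x|y)$ the \emph{height} of $x\in X$, and put
$$U_t(y)=\{x\in X:\ d(o,x)\le2At,\ (x|y)\ge t/2\}.$$

\begin{lem}\label{gates}
For all $A,\Lambda\ge1$ there is $t_0$ with the following property. Let $t\ge t_0$, and suppose that some $z\in\G$ satisfies $|z|\le At$ and $(z|y)\ge t$. Then a chain which avoids $U_t(y)$ and joins a point of height at most $t/2$ to a point of height at least $t$ has at least $\Lambda t$ steps.
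\end{lem}

\begin{proof}
We first claim that there is $L$ such that, for every $K$, there is $R$ with this property: if two chains of at most $K$ steps both go from height at most $s$ to height at least $s+L$, then their initial points are within distance $R$.

Let $\alpha$ be a geodesic from $o_Y$ to $yo_Y$, and let $x,x'$ be the ends of such a chain. By hyperbolicity, a geodesic from $\bar xo_Y$ to $\bar x'o_Y$ passes within $\delta'$ of $\alpha(s)$ and of $\alpha(s+L)$, where $\delta'$ depends only on $Y$. The element $\bar x^{-1}\bar x'$ lies in a finite set depending only on $K$. Hence the pair $\bar x^{-1}(\alpha(s),\alpha(s+L))$ is within $\delta'+1$ of a pair in a finite set $P_K\subset Y\times Y$. Let $w$ be the initial point of the second chain. Then $\bar w^{-1}\bar x$ sends a pair of $P_K$, whose two points are at distance at least $L-2\delta'-2$, within $2\delta'+2$ of another pair of $P_K$. Choose $L$ by acylindricity for $r=4\delta'+4$. Then only finitely many elements do this, which proves the claim.

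Let $b$ bound the change of height in one step. For large $t$, the interval $[t/2+b,t]$ contains at least $t/C_1$ intervals $[s,s+L]$ separated by gaps of length $2b$. A chain going up from height at most $t/2$ to height at least $t$ \emph{crosses} each of them, from its last point of height at most $s$ preceding its first point of height at least $s+L$. These crossings have no step in common, and they start at height at least $t/2$.

A chain along a geodesic from $o$ to $z$ has at most $At+1$ steps. So it crosses at least half of the intervals in at most $4AC_1$ steps each. Put $K=\max(4AC_1,2C_1\Lambda)$ and take $t_0\ge R(K)$. If the chain of the statement crossed one of these intervals in at most $K$ steps, the initial point of the crossing would lie in $B(o,At+R)$, hence in $U_t(y)$. So it needs more than $K$ steps for each of at least $t/2C_1$ intervals.
\end{proof}

\begin{lem}\label{add}
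For every $A$ there is $C_A$ such that, if $x,y\in\G$ are $(A,m)$-efficient and $(x|y)\le m$, then
$$|\Phi(x,y)-\Phi(x,o)-\Phi(o,y)|\le C_A\,m .$$
\end{lem}

\begin{proof}
We shall choose $\Lambda\ge10A$ depending only on $A$. Put $t_1=C_2m$, with $C_2$ large in terms of $A$ and $\Lambda$. If $\|x\|\le t_1$, then $|x|\le At_1$, and the assertion holds because $\Phi$ is coarsely Lipschitz. The same applies to $y$. So assume that $\|x\|,\|y\|>t_1$. Then $x\in U_{\|x\|}(x)$ and $y\in U_{\|y\|}(y)$.

Let $t_1/2\le s\le\|x\|$ and $\max(s,t_1)\le t\le\|y\|$. Take $z\in U_s(x)$ and $w\in U_t(y)$. Since $(z|x)>m+\delta$, we have $(z|y)\le m+\delta$. Thus, with respect to $y$, all points of $B(z,r_0)$ have height at most $t/4$, while $w$ has height at least $t/2$. By Lemma \ref{gates},
\begin{equation}\label{long}
\text{a chain from $w$ to $B(z,r_0)$ avoiding $U_{t/2}(y)$ has at least $\Lambda t/2$ steps.}
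\end{equation}
The symmetric statement holds when $s\ge t$. We use \eqref{long} repeatedly. We start from $(s,t)=(\|x\|,\|y\|)$ and halve the larger index until both are at most $t_1$.

A geodesic from $w$ to $z$ has length at most $4At$, so it meets $U_{t/2}(y)$. By induction, a geodesic from $x$ to $y$ meets $B(o,2At_1)$. Therefore
$$0\le|x|+|y|-d(x,y)\le4At_1 .$$

For the Green function, put
$$Q(s,t)=\sup\Big\{\frac{G(z,w)}{G(z,o)G(o,w)}:\ z\in U_s(x),\ w\in U_t(y)\Big\}.$$
Start $(\theta_j)$ at $w$ and stop it at its entrance time $\tau$ in $U_{t/2}(y)\cup B(z,r_0)$. By (G2), (G3) and \eqref{long},
\begin{align*}
G(w,z)&\le Q(s,t/2)\,G(z,o)\,\E_w[G(o,\theta_\tau);\tau<\infty]+Ce^{-c\Lambda t/2}\\
&\le Q(s,t/2)\,G(z,o)G(o,w)+Ce^{-c\Lambda t/2}.
\end{align*}
By (G1), $G(z,o)G(o,w)\ge e^{-CAt}$. Choosing $\Lambda$ large gives $Q(s,t)\le Q(s,t/2)+e^{-t}$. The errors in the induction add up to at most $2$, and at its end $Q\le e^{CAt_1}$. Hence $G(x,y)\le e^{CAt_1}G(x,o)G(o,y)$. The reverse inequality, with a uniform constant, is in (G1).
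\end{proof}

\begin{lem}\label{product}
Let $m\ge\delta$. If $g$ and $b$ are $(A,m)$-efficient and $(g^{-1}|b)\le m$, then $gb$ is $(7A,m)$-efficient.
\end{lem}

\begin{proof}
Let $t\ge m$. Suppose first that $\|g\|>t+m+\delta$. Then $(g|gb)=\|g\|-(g^{-1}|b)\ge t+\delta$. The element $z$ associated with $g$ and $t+\delta$ satisfies $|z|\le2At$ and $(z|gb)\ge t$.

Otherwise $\|g\|\le3t$ and $|g|\le3At$. Let $z$ be associated with $b$ and $4t$. Then $|gz|\le7At$, and either $gz=gb$ or $(gz|gb)\ge(z|b)-\|g\|\ge t$.
\end{proof}

\subsection{Perturbing the walk}

From now on assume that $h=\ell v$, and let $\mu$ be given by Lemma \ref{walk}. Its action on $Y$ is non-elementary and has an exponential moment. By \cite{BMSS} (see also \cite{MS}), there are $c,C$ such that, for all $n$, $t$ and $\g\in\G$,
\begin{equation}\label{progress}
\P[\|Z_n\|\le cn]\le Ce^{-cn},\qquad \P[(Z_n|\g)\ge t]\le Ce^{-ct}.
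\end{equation}
The same holds for the reflected walk. For $g\ne e$ and small real $\e$, let $\mu_\e$ be obtained from $\mu$ by adding $\e$ to the mass of $g$ and subtracting it from the mass of $e$. We write $\P_\e$ and $\E_\e$ for the corresponding walk. Let $m_A(y)$ be the least integer $m\ge1$ for which $y$ is $(A,m)$-efficient.

\begin{lem}\label{random}
There are $A_0$ and $C$, independent of $g$, such that for $|\e|\le\e(g)$, for all $n$ and all $\g\in\G$,
$$\E_\e\,m_{A_0}(Z_n^{\pm1})\le C,\qquad \E_\e(Z_n^{\pm1}|\g)\le C .$$
\end{lem}

\begin{proof}
Since $Z_n^{-1}$ has the law of the $n$-th position of the reflected walk, it suffices to treat $Z_n$. Fix a small $\eta>0$, independent of $g$, and choose $\e(g)$ so that $\mu_\e\le e^\eta\mu$. For events depending on the first $j$ steps we then have $\P_\e\le e^{\eta j}\P$.

Call $j$ \emph{bad} if
$$\|Z_j\|\le cj,\quad\text{or}\quad\|Z_j^{-1}Z_{j+1}\|\ge cj/2,\quad\text{or}\quad\max_{i\le j}|Z_i|\ge A_1j .$$
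For $A_1$ large, this event has exponentially small $\P$-probability. For $\eta$ small, the same is true for $\P_\e$. So the last bad index $J$ has an exponential tail, uniformly in $g$ and $\e$.

For $j>J$ we have $(Z_j|Z_{j+1})\ge cj/2$. For small $a>0$, the function $e^{-a(\cdot|\cdot)}$ is comparable to one satisfying the triangle inequality. Summing a geometric series gives
$$(Z_j|Z_n)\ge cj/2-C_3\qquad\text{for }J<j\le n .$$
Given $t\ge1$, put $j=\lceil2(t+C_3)/c\rceil$, and suppose that $j>J$. Then $z=Z_{\min(j,n)}$ satisfies $|z|\le A_1j\le A_0t$, and either $z=Z_n$ or $(z|Z_n)\ge t$. Thus $m_{A_0}(Z_n)\le C(1+J)$.

If moreover $(Z_n|\g)\ge t$, then $(z|\g)\ge t-\delta$. This last event depends on at most $j\le Ct$ steps. By \eqref{progress}, and for $\eta$ small,
$$\P_\e[(Z_n|\g)\ge t]\le\P_\e[J\ge j]+Ce^{\eta j-ct}\le Ce^{-c't}.\qedhere$$
\end{proof}

\begin{prop}\label{effbound}
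For every $A\ge A_0$ there is $C$ such that $|\Phi(g)|\le C$ whenever $g$ and $g^{-1}$ are $(A,1)$-efficient.
\end{prop}

\begin{proof}
We may assume that $g\ne e$. The function $\e\mapsto\E_\e\Phi(Z_n)$ is a polynomial, and
$$\frac d{d\e}\E_\e\Phi(Z_n)=\sum_{j=1}^n\E_\e\big[\Phi(a_jgb_j)-\Phi(a_jb_j)\big],$$
where $a_j$ and $b_j$ are independent products of $j-1$ and $n-j$ steps. Drop the index $j$ and put
$$m=\delta+m_{A_0}(a^{-1})+m_{A_0}(b)+(a^{-1}|b)+(g^{-1}|b)+(a^{-1}|gb).$$
By Lemma \ref{random} and independence, $\E_\e m\le C$. Apply Lemmas \ref{add} and \ref{product} to the pairs $(a^{-1},gb)$, $(g^{-1},b)$ and $(a^{-1},b)$. This gives
$$|\Phi(agb)-\Phi(ab)-\Phi(g)|\le Cm .$$
So the derivative differs from $n\Phi(g)$ by at most $C_4n$, where $C_4$ depends on $A$ but not on $g$. Take $\e$ with the sign of $\Phi(g)$. By \eqref{Z},
\begin{equation}\label{gain}
\E_\e\Phi(Z_n)\ge n|\e|\big(|\Phi(g)|-C_4\big)-o(n).
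\end{equation}

On the other hand, \eqref{Z} gives, for every $\eta>0$,
$$\E\,e^{\Phi(Z_n)-\eta|Z_n|}\le C\sum_{\g\in\G}e^{-(v+\eta)|\g|}=C_\eta<\infty .$$
The relative entropy of $\mu_\e^{\otimes n}$ with respect to $\mu^{\otimes n}$ is at most $C(g)\,n\e^2$. By Jensen's inequality,
$$\E_\e\Phi(Z_n)\le C(g)\,n\e^2+\eta\,\E_\e|Z_n|+\ln C_\eta .$$
Compare this with \eqref{gain} and divide by $n$. Letting $n\to\infty$, then $\eta\to0$, then $\e\to0$, we get $|\Phi(g)|\le C_4$.
\end{proof}

\subsection{From efficient elements to all elements}\label{all}

Fix $u\notin E(f)$. There is $\beta_1$ such that every $z\in X$ satisfies $|k(z)|\le\beta_1$ or $|k(uz)|\le\beta_1$. Otherwise geodesics issued from $o$ would stay near both $\langle f\rangle o$ and $u^{-1}\langle f\rangle o$ for arbitrarily long times. By discreteness, $u$ would then conjugate a non-trivial power of $f$ to a power of $f$.

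Consequently, for every $\g\in\G$ there are $u_1,u_2\in\{e,u\}$ such that $w=u_1\g u_2^{-1}$ satisfies
\begin{equation}\label{general}
|k(w)|\le\beta_2,\qquad|k(w^{-1})|\le\beta_2 ,
\end{equation}
for a constant $\beta_2$. Since $|\Phi(w)-\Phi(\g)|\le C$, it is enough to bound $\Phi(w)$ when \eqref{general} holds and $|w|$ is large. Then $w^{\pm1}o$ is far from $\langle f\rangle o$. In particular $w\notin E(f)$.

A geodesic from $w$ to $wf^N$ stays near $w\langle f\rangle o$, so it does not pass near $o$. As $f$ is contracting, this gives $|k(wf^N)|\le\beta_3:=\beta_2+\beta$ for all $N$. By \eqref{through}, for large $N$,
\begin{equation}\label{length}
d(f^{-N},wf^N)\ge|w|+2|f^N|-C .
\end{equation}

\smallskip
\emph{Step 1: padding.} Put $g_N=f^Nwf^N$. We claim that $g_N^{\pm1}$ is $(A,1)$-efficient for $N\ge N(w)$, with $A$ independent of $w$.

There is $\rho>0$ with $(f^j|f^N)\ge\rho j-C$ for $0\le j\le N$. Since $wf^+\ne f^-$, the products $(f^{-N}|wf^N)$ are bounded in $N$. So $(f^N|g_N)\ge\rho N-C(w)$. For $1\le t\le\rho N/2$, we can therefore take $z=f^j$ with $j\le Ct$. For $t\ge\rho N/2$, we take $z=g_N$, since $|g_N|\le2N|f|+|w|$. The elements $g_N^{-1}$ and $f^{\pm N}$ are treated in the same way. By Proposition \ref{effbound},
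\begin{equation}\label{padded}
|\Phi(f^{-N},wf^N)|\le C\quad\text{and}\quad|\Phi(f^N)|\le C\qquad\text{for }N\ge N(w),
\end{equation}
with $C$ independent of $w$.

\smallskip
\emph{Step 2: the upper bound.} By (G1),
$$G(f^{-N},o)\,G(o,w)\,G(w,wf^N)\le CG(f^{-N},wf^N).$$
With \eqref{length} and \eqref{padded} this gives $G(o,w)\le Ce^{-v|w|}$. Hence
\begin{equation}\label{upper}
G(x,y)\le Ce^{-v\,d(x,y)}\qquad\text{for all }x,y\in X .
\end{equation}

\smallskip
\emph{Step 3: removing the padding.} We claim that for every $a$ there is $a'$ with the following property. If $x=f^{\pm N}$ with $N$ large, $|k(y)|\le\beta_3$ and $\Phi(x,y)\le a$, then $\Phi(o,y)\le a'$.

Since $k$ is coarsely Lipschitz, there are constants $N_2>N_1\ge\beta_3+\beta$ such that every chain from $x$ to $B(y,r_0)$ first meets the set
$$W=\{z:\ N_1\le\pm k(z)\le N_2\}.$$
For $z\in W$ and $N\ge N_2+\beta$, \eqref{through} gives
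$$d(x,z)\ge|x|+d(o,z)-C,\qquad d(z,y)\ge d(z,o)+d(o,y)-C .$$
By \eqref{upper}, therefore,
$$G(x,z)G(z,y)\le Ce^{-v\,d(x,y)}e^{-2v\,d(o,z)}\qquad(z\in W).$$
Stop $(\theta_j)$ at its entrance in $W$. By (G2) and (G1),
$$G(x,y)\le C\sum_{\g D\cap W\ne\emptyset}G(x,\g)G(\g,y).$$
The series $\sum_\g e^{-2v|\g|}$ converges, and $G(x,y)\ge e^{-a}e^{-v\,d(x,y)}$. So, for some $R$ depending only on $a$, the terms with $|\g|>R$ contribute at most $G(x,y)/2$. The other terms contribute at most $C_RG(x,o)G(o,y)$. Using \eqref{upper} once more, we get
$$G(o,y)\ge c(a)\,e^{-v(d(x,y)-|x|)}\ge c(a)\,e^{-v\,d(o,y)},$$
which is the claim.

Apply the claim to $x=f^{-N}$ and $y=wf^N$, using \eqref{padded}. It shows that $\Phi(o,wf^N)=\Phi(f^N,w^{-1})$ is bounded above. Apply it again to $x=f^N$ and $y=w^{-1}$. It shows that $\Phi(w)$ is bounded above. Together with \eqref{upper}, this proves \eqref{pure}.

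\subsection{Normed planes}

Assume \eqref{pure}, and let $d(x,y)\ge r_0$. For $T\ge1$,
$$\int G(x,z)G(z,y)\,dz\le\int_0^\infty t\,p(t,x,y)\,dt\le TG(x,y)+Ce^{-cT}.$$
For a random walk the same estimate holds with sums. Taking $T=C\,d(x,y)$ and using \eqref{pure}, we obtain, for every $K$,
\begin{equation}\label{interval}
\Vol\{z:\ d(x,z)+d(z,y)\le d(x,y)+K\}\le C_K\,d(x,y).
\end{equation}

Suppose that $X$ contains a rough normed plane, with norm $\nu$. Let $\mathbf e$ be a unit vector at which $\nu$ is differentiable, and fix $R$. As $n\to\infty$,
$$\nu(s\mathbf e+\mathbf w)+\nu((n-s)\mathbf e-\mathbf w)=n+o(1),$$
uniformly for $n/3\le s\le2n/3$ and $\nu(\mathbf w)\le R$. The points $s\mathbf e+\mathbf w$ contain at least $cRn$ points whose images in $X$ are centres of disjoint unit balls. Let $x$ and $y$ be the images of $0$ and $n\mathbf e$. For large $n$, these balls lie in the set in \eqref{interval}, with $K$ independent of $R$. For large $R$ this contradicts \eqref{interval}. The proof of Theorem \ref{green} is complete. \qed

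\section{Proof of Proposition \ref{anosov}}

In this section $(\cdot|\cdot)_p$ is the Gromov product of $X$ at $p$. For a function $F$ on $X\times X$, write
$$[x,x';y,y']_F=F(x,y)+F(x',y')-F(x,y')-F(x',y).$$
The first lemma is the H\"older form of Ancona's inequality (compare \cite{A}, \cite{Go}). Under \eqref{pure} it has a short proof.

\begin{lem}\label{holder}
For every $a$ there are $c,C,T_0$ such that, if $(x|y)_p\le a$, $(x'|y)_p\le a$ and $(y|y')_p\ge T\ge T_0$, then $|[x,x';y,y']_{\ln G}|\le Ce^{-cT}$.
\end{lem}

\begin{proof}
Let $L>r_0+2$ be large. Let $p_i$ be the point at distance $iL$ from $p$ on the geodesic to $y$, and put $V_i=\{z:(z|y)_p\le iL\}$. Let $I$ be the largest integer with $(I+2)L\le T$. The functions $u=G(\cdot,y)$ and $u'=G(\cdot,y')$ are harmonic near $V_I$. Geodesics from $V_I$ to $y$ and to $y'$ pass near $p_{I+1}$. So by \eqref{pure}, $\sup_{V_I}u'/u\le C\inf_{V_I}u'/u$.

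Let $i+2\le I$ and $z\in V_i$. Run the Doob transform of Brownian motion by $u$ from $z$, and let $\tau$ be its exit time from $V_{i+2}$. Up to time $\tau$, the function $u'/u$ of this process is a bounded martingale. The probability that the process visits $B(p_{i+1},1)$ is comparable to $G(z,p_{i+1})u(p_{i+1})/u(z)$. By \eqref{pure} and hyperbolicity, this is at least some $c_1>0$ independent of $L$. From a point $w\in\partial V_{i+2}$, the corresponding probability is at most
$$Ce^{-2v(w|y)_{p_{i+1}}}\le Ce^{-2vL}.$$
Fix $L$ so that this is at most $c_1/2$. Then the ball is visited before time $\tau$ with probability at least $c_1/2$.

Let $m_-$ and $m_+$ be the infimum and the supremum of $u'/u$ on $V_{i+2}$. Apply Harnack's inequality on $B(p_{i+1},2)$ to $u'-m_-u$ and to $m_+u-u'$. It follows that the oscillation of $u'/u$ on $V_i$ is at most $(1-c_2)(m_+-m_-)$, for some $c_2>0$. Iterating from $i=I$ down to $i$ about $a/L$ proves the lemma.
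\end{proof}

Next we show that the cross ratios of $-\ln G$ and of $vd$ agree at infinity. The argument is Otal's recovery of cross ratios from translation lengths \cite{Ot}.

\begin{lem}\label{cross}
Let $\zeta,\zeta',\xi,\xi'\in\partial X$ with $\{\zeta,\zeta'\}\cap\{\xi,\xi'\}=\emptyset$. Then $[x,x';y,y']_\Phi\to0$ as $(x,x',y,y')\to(\zeta,\zeta',\xi,\xi')$.
\end{lem}

\begin{proof}
Put $\Psi(x,y)=\Phi(x,o)+\Phi(o,y)-\Phi(x,y)$. This function extends continuously to $(X\cup\partial X)^2$ minus the diagonal of $\partial X$. For the part coming from $\ln G$, this follows from Lemma \ref{holder}, applied in each variable. For the part coming from $d$, note that when $(x|y)_o$ stays bounded there is $R$ such that
$$d(x,o)+d(o,y)-d(x,y)=\max_{d(o,z)\le R}\big(d(x,o)-d(x,z)+d(y,o)-d(y,z)\big).$$
The functions of $z$ on the right converge uniformly, by the convergence to Busemann functions in a Hadamard manifold.

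Let $\g\in\G$ be axial, with attracting point $\g^+$. Then
$$\Phi(\g^{j+1})-\Phi(\g^j)=\Phi(\g)-\Psi(\g^{-1},\g^j)\longrightarrow\Phi(\g)-\Psi(\g^{-1},\g^+).$$
Since $\Phi$ is bounded, the limit is zero. Now let $\g_n\to\xi$ and $\g_n^{-1}\to\zeta$. Such sequences exist by cocompactness. For large $n$ the element $\g_n$ is axial, and $\g_n^+\to\xi$. So $\Phi(\g_n)\to\Psi(\zeta,\xi)$.

Choose $\g_n'$ in the same way for $(\zeta',\xi')$. Then $\g_n\g_n'\to\xi$ and $(\g_n\g_n')^{-1}\to\zeta'$. Passing to the limit in
$$\Phi(\g_n\g_n')=\Phi(\g_n)+\Phi(\g_n')-\Psi(\g_n^{-1},\g_n')$$
gives $\Psi(\zeta',\xi)+\Psi(\zeta,\xi')=\Psi(\zeta,\xi)+\Psi(\zeta',\xi')$. This is the assertion.
\end{proof}

Suppose now that a unit speed geodesic $\alpha$ has a unit perpendicular parallel Jacobi field $J$. Then the sectional curvature of the plane spanned by $\dot\alpha$ and $J$ vanishes. Hence the metric induced by $(t,s)\mapsto\exp_{\alpha(t)}(sJ(t))$ is $ds^2+(1+O(|s|^3))\,dt^2$, uniformly in $t$.

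Let $T$ be large, and put $\e=T^{-3}$, $p=\alpha(0)$ and $z=\exp_{\alpha(T)}(\e J(T))$. The curve $s=\e(t+T)/2T$ joins $\alpha(-T)$ to $z$, so
$$d(\alpha(-T),z)\le2T+\frac{\e^2}{4T}+C\e^3T .$$
The triangle $p,\alpha(T),z$ has a right angle at $\alpha(T)$. By comparison, $d(p,z)\ge\sqrt{T^2+\e^2}$. Therefore, for large $T$,
\begin{equation}\label{excess}
d(\alpha(-T),p)+d(p,z)-d(\alpha(-T),z)\ge\frac{\e^2}{4T}-C\e^3T\ge\frac1{8T^7}.
\end{equation}

Let $\alpha'$ be the unit speed geodesic with $\alpha'(0)=p$ which passes through $z$ at a positive time. For $S>T+1$, put
$$x=\alpha(-S),\quad x'=\alpha'(-S),\quad y=\alpha(S),\quad y'=\alpha'(S).$$
We have $d(x,y)=d(x',y')=2S$ and $d(x',y)\le2S$. By \eqref{excess}, $d(x,y')\le2S-1/8T^7$. Thus
$$[x,x';y,y']_d\ge\frac1{8T^7}.$$

The angle between $\alpha$ and $\alpha'$ at $p$ is less than $\pi/2$. So $d(\alpha'(-t),\alpha(t))\ge\sqrt2\,t$ for $t\ge0$, and by hyperbolicity $(x'|y)_p$ is bounded independently of $S$ and $T$. Also $(x|y)_p=0$ and $(y|y')_p\ge T-1$. Lemma \ref{holder} gives $|[x,x';y,y']_{\ln G}|\le Ce^{-cT}$. Letting $S\to\infty$ and using Lemma \ref{cross}, we obtain
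$$\frac v{8T^7}\le Ce^{-cT}.$$
This is false for large $T$. \qed

\section{Proofs of Corollary \ref{cor} and Theorem \ref{bottom}}

\subsection{Proof of Corollary \ref{cor}}

In each case we exhibit a contracting element and a rough normed plane. Theorem \ref{green} then gives $h\ne\ell v$.

(a) The group $\G=\pi_1(M)$ has a non-parabolic element $f$ of infinite order, and the maximal virtually cyclic subgroup containing $f$ can be added to the peripheral structure \cite{O1}. The geodesic space $X$ is asymptotically tree-graded with respect to the orbits of the peripheral cosets \cite{DS}. In such a space, if the projections of two points to a peripheral set are far apart, every geodesic between the points passes near both projections \cite{Si1}. So $f$ is contracting.

Let $P\simeq\Z^k$ have finite index in a peripheral subgroup. Geodesics between points of $Po$ stay in a bounded neighbourhood of $Po$ \cite{DS}. Hence, on $Po$, the distance $d$ is the length metric of a connected neighbourhood on which $P$ acts cocompactly. By Burago's theorem \cite{Bu}, it differs from a norm by a bounded amount. As $k\ge2$, this gives a rough normed plane.

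(b) The defining graph is not a join, so $\G$ has a contracting element for the standard word metric (see \cite{Y}). The graph has an edge, and the two corresponding generators span an isometrically embedded copy of $\Z^2$ with the $\ell^1$ norm. \qed

\subsection{Proof of Theorem \ref{bottom}}

By \eqref{ineq} we may assume that $4\lambda_0=h>0$. Let $\nu_x$ be the harmonic measures on the minimal Martin boundary of $X$, and let $K_\zeta(x)=\frac{d\nu_x}{d\nu_o}(\zeta)$. Choose $x$ uniformly in $D$. Then choose independently $\zeta$ with law $\nu_x$ and $y$ with law $p(t,x,y)\,dy$. Since $K_\zeta$ is harmonic, the law of $(y,\zeta)$ modulo $\G$ does not depend on $t$. Let $\phi$ be a positive solution of $\Delta\phi=-\lambda_0\phi$. Consider the vector fields, in the variable $y$,
$$\mathbf a=\nabla\ln p(t,x,\cdot),\qquad\mathbf b=\nabla\ln K_\zeta,\qquad\mathbf c=2\nabla\ln\phi .$$
The fields $\mathbf b$ and $\mathbf c$ and their first derivatives are uniformly bounded, by Harnack's inequality and elliptic estimates. They satisfy
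$$\Div\mathbf b=-|\mathbf b|^2,\qquad\Div\mathbf c=-2\lambda_0-\tfrac12|\mathbf c|^2 .$$
Kaimanovich's formula \cite{K} states that $\E|\mathbf b|^2=h$. For any bounded field $V$ with bounded divergence, integration by parts gives $\E\Div V=-\E\langle V,\mathbf a\rangle$. Applying this to $\mathbf b$ and to $\mathbf c$, we find
$$\E|\mathbf a-\mathbf b|^2=\E|\mathbf a|^2-h,\qquad\E|\mathbf a-\mathbf c|^2=\E|\mathbf a|^2-4\lambda_0 .$$
Now $\E|\mathbf a|^2$ is the derivative in $t$ of the mean entropy of $p(t,x,\cdot)$. So both quantities tend to zero along some sequence $t\to\infty$, and so does $\E|\mathbf b-\mathbf c|^2$.

Integrate by parts with $V=|\mathbf b|^2(\mathbf b-\mathbf c)$ and pass to the limit along this sequence. We get
$$\E\big[|\mathbf b|^2\big(2\lambda_0-\tfrac12|\mathbf b|^2\big)\big]=0,$$
that is, $\E|\mathbf b|^4=h^2=(\E|\mathbf b|^2)^2$. Hence $|\nabla\ln K_\zeta|=\sqrt h$ everywhere, for almost every $\zeta$. Therefore
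$$ht=\E[\ln K_\zeta(x)-\ln K_\zeta(y)]\le\sqrt h\;\E\,d(x,y).$$
So $\ell\ge\sqrt h$, and $\ell^2=h$ by \eqref{ineq}. In non-positive curvature this equality implies that $X$ is symmetric, by \cite{L4}, subsection 2.3. \qed

\end{document}
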